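\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
\newcommand{\sG}{\mathsf G}
\newcommand{\e}{\varepsilon}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

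\title[Pointwise multiple ergodic theorems along Hardy sequences]{Pointwise and quantitative multiple ergodic theorems along Hardy field sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A44; Secondary: 37A30, 11B30.}
\keywords{Ergodic averages, pointwise convergence, Hardy fields, box norms}

\begin{document}

\begin{abstract}
Let $a$ be a Hardy field function of polynomial growth whose distance from every real polynomial is at least a fixed power of $t$, such as $t\log t$ or $t^c$ for any non-integer $c>0$. We prove that, for any number of commuting transformations, the multiple ergodic averages along $\floor{a(n)}$ are within $O(\exp(-(\log N)^\sigma))$ in $L^2$ of weighted averages along $n$, uniformly over all systems. Hence, at almost every point, the averages along $\floor{a(n)}$ converge if and only if those along $n$ do, and the limits agree. In particular, Bourgain's double recurrence theorem holds along $\floor{n^c}$ for every non-integer $c>0$, and averages of any length converge pointwise in mixing systems. We also obtain bounds in the multidimensional Szemer\'edi theorem with differences $\floor{a(n)}$, and an asymptotic formula for progressions of primes with such differences.
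\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $T_1,\dots,T_k$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$. We call $(X,\mu,T_1,\dots,T_k)$ a system. This article concerns the averages
\begin{equation}\label{hardy}
\frac1N\sum_{n=1}^N f_1(T_1^{\floor{a(n)}}x)\cdots f_k(T_k^{\floor{a(n)}}x),
\end{equation}
where $a$ has polynomial growth and belongs to a Hardy field $\mathcal H$. Much is known about mean convergence with Hardy iterates. For one transformation, Frantzikinakis \cite{Fr10} treated the iterates $\floor{a(n)},\dots,k\floor{a(n)}$, and Tsinas \cite{Ts} found characteristic factors for general families and proved that independent families are jointly ergodic. The latter results were carried over to commuting transformations, for pairwise independent iterates, in \cite{DKKST}. These theorems come with no rate and do not describe individual orbits. We show that, up to a small error that does not depend on the system, \eqref{hardy} is a weighted form of the linear average
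\begin{equation}\label{linear}
\frac1N\sum_{n=1}^N f_1(T_1^{n}x)\cdots f_k(T_k^{n}x).
\end{equation}
The error is small enough to identify the pointwise convergence problems for \eqref{hardy} and \eqref{linear}.

\subsection{Statement of the problem and main results}
Frantzikinakis conjectured that \eqref{hardy} and \eqref{linear} have the same limit in the mean when $a(t)=t^c$ with $c>0$ not an integer; see \cite[Problem 29]{Fr16} and \cite[Conjecture 1]{FK2}. For two transformations, the following is known.

\begin{known}[{\cite[Theorem 1.1]{FK2}}]\label{FK}
Let $a\in\mathcal H$ have polynomial growth and satisfy $|a(t)-cp(t)|\succ\log t$ for all $c\in\R$ and $p\in\Z[t]$. If $k=2$, then \eqref{hardy} and \eqref{linear} have the same weak limit, for every system and all bounded $f_1,f_2$.
\end{known}

Pointwise convergence of \eqref{hardy} for $k=1$ was studied in \cite{BKQW}. For $k=2$, Daskalakis \cite{Da1,Da2} obtained pointwise theorems along $\floor{n^c}$ in the range $1<c<23/22$, where the sequence is quite dense; see also \cite{Mo} for related work. We allow any $k$ and any polynomial rate of growth, under the following condition.

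\begin{definition}
A positive function $a\in\mathcal H$ of polynomial growth is \emph{separated} if there is $\e\in(0,1)$ such that
\begin{equation}\label{sep}\tag{\bf S}
|a(t)-p(t)|\succ t^{\e}\qquad\text{for every }p\in\R[t].
\end{equation}
\end{definition}

Examples are $t^c$ for non-integer $c>0$, $t\log t$, $t^{\sqrt2}/\log t$ and $t^{5}+\sqrt t$. We take $a$ to be defined and continuous on $[1,\infty)$. Our main result is the following.

\begin{theorem}\label{main}
Let $a$ be separated and $k\ge1$. There are $C,\sigma>0$, depending only on $a$ and $k$, such that for every system, all $1$-bounded functions $f_1,\dots,f_k$ and all $N\geq1$,
\[
\norm[\Big]{\frac1N\sum_{n=1}^N\prod_{i=1}^kT_i^{\floor{a(n)}}f_i-\frac1N\int_1^N\prod_{i=1}^kT_i^{\floor{a(t)}}f_i\,dt}_{L^2(\mu)}\le C\exp\big(-(\log N)^\sigma\big).
\]
\end{theorem}

The integral is an average of $\prod_iT_i^mf_i$ over all integers $m$ up to $a(N)$, with a slowly varying weight. By Tao's theorem \cite{Tao08}, the conjecture above follows for every $k$. The point of Theorem \ref{main}, however, is the rate.

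\subsection{Pointwise convergence}

\begin{theorem}\label{pointwise}
Let $a$ be separated. For every system and all $f_1,\dots,f_k\in L^\infty(\mu)$, the following holds for almost every $x$: the averages \eqref{hardy} converge at $x$ if and only if the averages \eqref{linear} do, and then the two limits are equal.
\end{theorem}

We prove nothing new about \eqref{linear} itself. But every pointwise theorem for those averages now holds along all separated functions. We list three, which come respectively from \cite{Bo}, \cite{OAI} and \cite{DS}.

\begin{corollary}
Let $a$ be separated and let $f_1,\dots,f_k$ be bounded.
\begin{enumerate}
\item[i)] For every $(X,\mu,T)$ and all $p,q\in\Z$, the averages $\frac1N\sum_{n\le N}f_1(T^{p\floor{a(n)}}x)f_2(T^{q\floor{a(n)}}x)$ converge almost everywhere.
\item[ii)] If $T$ is mixing, then $\frac1N\sum_{n\le N}\prod_{j=1}^kf_j(T^{j\floor{a(n)}}x)\to\prod_{j=1}^k\int f_j\,d\mu$ almost everywhere.
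\item[iii)] In an ergodic distal system, the averages \eqref{hardy} converge almost everywhere.
\end{enumerate}
\end{corollary}

\subsection{Combinatorial applications}
Fix non-zero $v_1,\dots,v_k\in\Z^D$. Let $\delta(M)$ be the largest density of a subset of $[M]^D$ containing no pattern
\begin{equation}\label{pattern}
x,\ x+mv_1,\ \dots,\ x+mv_k\qquad(m\ge1),
\end{equation}
and define $\delta_a(M)$ in the same way, forbidding only the patterns in which $m=\floor{a(n)}$ for some $n$. For $D=1$, it was shown in \cite{FW} that $\delta_a(M)\to0$.

\begin{corollary}\label{szem}
If $a$ is separated, then $\delta_a(M)\ll\delta\big(\floor{\exp((\log M)^\sigma)}\big)$ for some $\sigma>0$.
\end{corollary}

By \cite{LSS2}, this gives $\delta_a(M)\ll\exp(-(\log\log M)^{\sigma'})$ for arithmetic progressions of any length. By \cite{JLLOS}, it gives $\delta_a(M)\ll\exp(-(\log M)^{\sigma'})$ for corners in $\Z^2$. The saving in Theorem \ref{main} beats all powers of $\log N$, so it also applies to the von Mangoldt function $\Lambda$.

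\begin{corollary}\label{primes}
Let $a$ be separated, and let $\mathfrak S_k>0$ be the singular series of the forms $x,x+m,\dots,x+km$. Then
\[
\lim_{N\to\infty}\frac1{Na(N)}\sum_{N<n\le2N}\ \sum_{1\le x\le a(N)}\ \prod_{j=0}^k\Lambda\big(x+j\floor{a(n)}\big)=\mathfrak S_k.
\]
\end{corollary}

\subsection{General overview of the proof and organization of the paper}
As in \cite{Fr10,Ts}, we replace $a$ by a Taylor polynomial on intervals $[N,N+N^{1-\eta}]$. In Section \ref{reduction} we encode its values in a sparse density $\nu$ on a cyclic group. The task is then to show that $\nu(x_0+\dots+x_k)-1$ is almost orthogonal to products of functions that each omit one variable. There are three difficulties.

First, PET induction \cite{Be} detects only the leading coefficient, which for a Taylor polynomial is the smallest one. So it finds structure on a scale that may be far below the gaps of the sequence. In Section \ref{polysection} we enlarge the scale, one coefficient at a time.

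Second, the resulting structure has degree depending on $\eta$, and at such degrees $\nu$ is not equidistributed. Indeed, $e(a^{-1}(m))$ is locally a polynomial phase of degree about $1/\eta$, and it equals $1$ at $m=a(n)$. We therefore lower the degree to a level depending only on $k$ before using nilsequences. For one transformation this is done in Section \ref{singlesection}.

Third, commuting transformations lead to box norms in which several directions are repeated, and we have no quantitative inverse theorem for these. We avoid the need for one by proving a stronger statement, in which a single function may depend on all the variables, provided that it is a Gowers dual function in the variable it should omit. This statement admits an induction on $k$ (Section \ref{generalsection}). The exceptional function cannot be replaced by its own dual in the usual way, and Lemma \ref{extract} is the substitute.

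Several ideas come from earlier work. Degree lowering and Lemma \ref{interchange} are due to Peluse and Prendiville \cite{PP}. Passing control back and forth between two functions is the seminorm smoothing of Frantzikinakis and Kuca \cite{FK1,FK2}. Concatenation originates in \cite{TZ}, and the recursive description of dual functions in \cite{Tao06}. Quantitative comparisons of polynomial and linear patterns, based on the same results about nilsequences that we use, appear in \cite{KKL2} for corners in $\Z^2$ and in \cite{AS} for arithmetic progressions.

\subsection{Some open problems}

\begin{problem}
Does Theorem \ref{main} hold with error $N^{-\sigma}$? Does Theorem \ref{pointwise} hold if $t^\e$ in \eqref{sep} is replaced by a large power of $\log t$?
\end{problem}

Our method does not cover several non-proportional iterates. It needs equidistribution against nilsequences of bounded degree, and for a pair such as $(t^{3/2},t^{5/2})$ this is obstructed by the algebraic relation between the two functions.

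\begin{problem}
Suppose that every non-trivial linear combination of $a_1,\dots,a_k\in\mathcal H$ has polynomial growth and satisfies \eqref{sep}. Does the joint ergodicity theorem of \cite{Ts} hold pointwise?
\end{problem}

\subsection*{Notational conventions}
We write $[M]=\{1,\dots,M\}$ and $e(t)=e^{2\pi it}$. The symbol $\E$ denotes an average, $\mathcal C$ denotes complex conjugation, and $\norm{t}$ is the distance from $t$ to $\Z$. We write $f\prec g$ if $f/g\to0$.

In the proofs, all objects may depend on $N\to\infty$ unless they are called \emph{fixed}, and implied constants may depend on fixed objects. A quantity $A$ is
\begin{itemize}
\item \emph{tame} if $|A|\le\exp((\log N)^{o(1)})$;
\item \emph{significant} if $1/A$ is tame;
\item \emph{negligible} if $A\ll\exp(-(\log N)^\sigma)$ for some fixed $\sigma>0$.
\end{itemize}
Two functions $f,g$ \emph{correlate} if $\E fg$ is significant. A quantity that is not negligible is significant along a subsequence, and we pass to subsequences without comment. Our statements concern arbitrary sequences of data. They are therefore uniform over families, as one sees by choosing the worst member for each $N$.

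\section{Background material}

\subsection{Preliminaries on Hardy fields}
A Hardy field is a field of germs of real functions at $+\infty$ that is closed under differentiation. We assume that $\mathcal H$ contains $\R[t]$. Its elements are eventually monotone, and any two are comparable in growth. If $f\in\mathcal H$ has \emph{polynomial size}, meaning $t^{-C}\prec f\prec t^C$ for some $C$, then
\begin{equation}\label{derivs}
f'\ll\frac ft;\qquad f'\gg\frac{f}{t\log^2t}\ \text{ if }|f|\to0\text{ or }\infty;\qquad f'\gg\frac ft\ \text{ if }f\succ t^\e.
\end{equation}
See \cite[Lemma 2.1]{Fr09} and the appendix of \cite{Ts}. In particular, $f$ varies by a bounded factor on $[N,2N]$.

\subsection{Box norms and dual functions}
Let $\Omega$ be a finite abelian group. A \emph{box} is either a subgroup or a multiset
\[
B=\Big\{\sum_{i=1}^rn_iv_i:\ n_i\in\Z,\ |n_i|\le M_i\Big\},\qquad v_i\in\Omega,\quad r=O(1).
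\]
The box $\rho B$ is obtained by replacing each $M_i$ with $\rho M_i$; for a subgroup, $\rho B=B$. Let $B^*$ be the distribution of $b-b'$ for independent uniform $b,b'\in B$. Translation by an element of $\rho B$ changes $B^*$ by $O(\rho)$ in total variation.

Put $\Delta_hf=f(\cdot+h)\overline f$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ when $h=(h_1,\dots,h_s)$. For a list $\bB=(B_1,\dots,B_s)$ of bounded length, let $\bB^*$ be the product of the $B_i^*$ and define
\[
\norm f_{\bB}^{2^s}=\E_{h\sim\bB^*}\E_{x\in\Omega}\Delta_hf(x).
\]
This is a translation invariant seminorm, symmetric in the boxes, and it does not decrease when a box is appended. If $\bC$ has length $s'$, then $\norm f_{\bB,\bC}^{2^{s+s'}}=\E_{h\sim\bB^*}\norm{\Delta_hf}_{\bC}^{2^{s'}}$. When every $B_i$ is $\Omega$ we get the Gowers norm $U^s$. A \emph{dual function along $\bB$} is a function
\[
\Xi(x)=\E_{h\sim\bB^*}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}F_\omega(x+\omega\cdot h)
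\]
with $1$-bounded \emph{constituents} $F_\omega$. A dual function along a sublist of $\bB$ is also one along $\bB$.

\begin{lemma}\label{boxes}
Let $f$ be $1$-bounded.
\begin{enumerate}
\item[i)] If $s\ge2$ and $B_1^*\le A\,C^*$, then $\norm f_{B_1,\dots,B_s}^{2^s}\le A\norm f_{C,B_2,\dots,B_s}^{2^s}$.
\item[ii)] Suppose that translation by any element of $C_i$ changes $B_i^*$ by $O(\rho)$ in total variation, for each $i$. Then $|\E f\Xi|\le\norm f_{\bC}+O(\rho)$ for every dual function $\Xi$ along $\bB$. In particular $\norm f_{\bB}^{2^s}\le\norm f_{\bC}+O(\rho)$.
\item[iii)] A product of boundedly many dual functions, along $\rho_1\bB,\rho_2\bB,\dots$, is uniformly within $O(\rho/\min\rho_j)$ of an average of dual functions along $\rho\bB$. The new constituents are products of translates of the old ones.
\end{enumerate}
For lists of subgroups, iii) and the case $\bC=\bB$ of ii) hold without error terms.
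\end{lemma}

\begin{proof}
Part i) follows from $\norm f_{\bB}^{2^s}=\E_{h\sim B_1^*}\norm{\Delta_hf}_{B_2,\dots,B_s}^{2^{s-1}}$. For ii), replace $x$ by $x+\sum c_i$ and $h_i$ by $h_i-c_i$, and average over $c_i\in C_i$. Each constituent is now independent of some $c_i$, and $s$ applications of the Cauchy--Schwarz inequality remove them all. For iii), add a common $h'\sim(\rho\bB)^*$ to the variables $h$ of all the factors.
\end{proof}

In particular, if $s\ge2$ and both $\rho\le1$ and $\norm f_{\rho\bB}$ are significant, then so is $\norm f_\bB$.

\begin{lemma}[Dual--difference interchange]\label{interchange}
Let $h,h^0,h^1$ range over a product of $s$ subgroups of $\Omega$. Let $D=\E_m\Phi_m$ be any average of $1$-bounded functions, and let $\chi_h$ be $1$-bounded. Then
\[
\big|\E_h\E_x\Delta_hD(x)\chi_h(x)\big|^{2^s}\le\E_{h^0,h^1}\E_m\E_x\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Big[\Phi_m\Big(x+\sum_ih_i^{\omega_i}\Big)\chi_{h^\omega}(x)\Big],
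\]
where $h^\omega=(h_1^{\omega_1},\dots,h_s^{\omega_s})$.
\end{lemma}

\begin{proof}
Expand only the factor $D(x+\sum h_i)$. Every other copy of $D$ is independent of some $h_i$, and is removed by the Cauchy--Schwarz inequality in that variable.
\end{proof}

Note that the copies of $\Phi_m$ on the right form a translate of $\Delta_{h^0-h^1}\Phi_m$. We also need the quantitative concatenation theorem of Kravitz, Kuca and Leng.

\begin{known}[{\cite[Section 6]{KKL1}}]\label{concat}
For fixed $s$ and a fixed power $q$ of $2$, there is a fixed $r\geq q$ with the following property. Let $f$ be $1$-bounded, let $B_{j,i}$ $(j\in[s]$, $i\in I)$ be finite multisets in $\Omega$, and suppose that $\E_{i\in I}\norm f_{B_{1,i},\dots,B_{s,i}}\ge\delta$. Then $\E_{i_1,\dots,i_r\in I}\norm f_{\bC}\gg\delta^{O(1)}$, where $\bC$ lists the sums $\sum_{l\in J}B_{j,i_l}$ for $j\in[s]$ and $J\subset[r]$ with $|J|=q$.
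\end{known}

\subsection{Nilsequences}
We use the terminology of \cite{GT12,LSS1}. A filtered nilmanifold $\sG/\Gamma$ of bounded degree is \emph{tame} if it has dimension $(\log N)^{o(1)}$ and tame complexity. A \emph{tame nilsequence} is a sequence $F(g(m)\Gamma)$ on such a nilmanifold, where $g$ is a polynomial sequence and $F$ is $1$-bounded with tame Lipschitz constant. Products of boundedly many tame nilmanifolds are tame, as are subnilmanifolds and quotients defined by subgroups of tame rationality. Moreover, $F$ can be approximated uniformly, to any significant accuracy, by a tame sum of functions with tame vertical frequencies and Lipschitz norms; see \cite{Le,LSS1}. A real polynomial $\sum c_\alpha n^\alpha$ is \emph{smooth on $[M]^r$} if $M^{|\alpha|}\norm{c_\alpha}$ is tame for all $\alpha\ne0$.

\begin{known}[{\cite[Theorem 1.2]{LSS1}}]\label{inverse}
If $f$ is $1$-bounded and $\norm f_{U^{s+1}[M]}$ is significant, then $f$ correlates on $[M]$ with a tame nilsequence of degree at most $s$.
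\end{known}

\begin{known}[{\cite{Le}; see also \cite[Section 5 and Appendix B]{LSS1}}]\label{leng}
Let $\sG/\Gamma$ be tame of step $s$, and let $M\ge N^{1/2}$.
\begin{enumerate}
\item[i)] Let $F$ have tame Lipschitz norm and a tame vertical frequency $\xi$ with respect to the last term $\sG_{(s)}$ of the lower central series. Let $g$ be a polynomial map on $\Z^r$, with $r$ fixed. If $\E_{n\in[M]^r}F(g(n)\Gamma)$ is significant, then there are at most $\dim\sG$ horizontal characters $\chi_i\colon\sG\to\R$ of tame size such that each $\chi_i\circ g$ is smooth on $[M]^r$, and $\xi$ vanishes on $\sG'_{(s)}$, where $\sG'=\bigcap_i\ker\chi_i$.
\item[ii)] If $r=1$ and $\chi_i$ are at most $\dim\sG$ horizontal characters of tame size with $\chi_i\circ g$ smooth on $[M]$, then $g=\epsilon g'\gamma$ for polynomial sequences with the following properties. The sequence $g'$ takes values in $\bigcap_i\ker\chi_i$, the sequence $\gamma$ has tame rationality and tame period modulo $\Gamma$, and $\epsilon$ has tame size and increments at most $A/M$ on $[M]$, with $A$ tame.
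\end{enumerate}
\end{known}

\section{Reduction to an estimate on a cyclic group}\label{reduction}

\subsection{The main proposition}
From now on $a$ is a fixed separated function. Fix $C_0\geq1$ with $a\prec t^{C_0}$. Fix a small $\eta>0$ and an integer $d\ge(C_0+4)/\eta$, and put
\[
H=\floor{N^{1-\eta}},\qquad L=\floor{H^{1/2}},\qquad U=HL^{2d},\qquad V=\floor{UN^\eta}.
\]
We measure the values of $a$ in units of $1/V$. Let
\[
P(t)=\sum_{j=1}^d\beta_jt^j,\qquad\beta_j=\floor{Va^{(j)}(N)/j!}\ \ (j<d),\qquad\beta_d=1.
\]
By Taylor's formula,
\begin{equation}\label{taylor}
P(t)=V\big(a(N+t)-a(N)\big)+O(U)\qquad(0\le t\le H).
\end{equation}
Choose a prime $Q=(1+O(N^{-\eta}))Va'(N)H$, which exists by the classical bounds on gaps between primes. Note that $Q/V\ge N^{\e/2}$. Identify $G=\Z/Q\Z$ with $\{0,\dots,Q-1\}$. Let $\nu$ be the density, with respect to the uniform probability on $G$, of
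\begin{equation}\label{nu}
P(n)+u\bmod Q,\qquad u=\sum_{i=0}^{2d}u_iL^i,
\end{equation}
where $n,u_0,\dots,u_{2d}$ are independent and uniform in $[H]$. The term $u=O(U)$ blurs the values of $a$ by $O(N^{-\eta})$, and so removes the arithmetic of the rounded coefficients. We have $P(n)+u=Q(n/H+O(N^{-\eta}))$. Using also the average over $u_0$, we get
\begin{equation}\label{progressions}
\E(\nu-1)1_J=O(N^{-\eta})
\end{equation}
for every arithmetic progression $J\subset[0,Q)$ with tame difference.

For $\ell\ge1$, let $\cN(\ell)$ be the convex hull of the dual functions on $G$ along $\ell$ copies of $G$. Thus $\cN(1)$ consists of the constants of modulus at most $1$. Let $\Omega=G^{k+1}$, with coordinates $x_0,\dots,x_k$, and let $\cN_i(\ell)$ be the set of functions on $\Omega$ that lie in $\cN(\ell)$ as functions of $x_i$, for all values of the other variables. This set is closed under averages, translations, conjugation and, by Lemma \ref{boxes} iii), products. It contains every $1$-bounded function that is independent of $x_i$.

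Below, $f=(f_1,\dots,f_k)$ is a tuple of $1$-bounded functions on $\Omega$ with $f_i$ independent of $x_i$, and $\Delta_hf=(\Delta_hf_1,\dots,\Delta_hf_k)$. For $w\colon G\to\R$ we write
\[
\cI_w(F;f)=\E_{x\in\Omega}\,w(x_0+\dots+x_k)F(x)f_1(x)\cdots f_k(x).
\]

\begin{proposition}\label{cut}
Fix $k\ge0$ and $\ell\ge1$. If $\eta$ is small enough in terms of $a,k,\ell$, then $\cI_{\nu-1}(F;f)$ is negligible for all $F\in\cN_0(\ell)$ and all $f$.
\end{proposition}

We say that $\nu$ is \emph{$\ell$-neutral} if the case $k=0$ holds, that is, if $\E(\nu-1)F$ is negligible for $F\in\cN(\ell)$. This is trivial for $\ell=1$.

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T_0$ be the identity and $c(n)=\int\prod_{i=0}^kT_i^nf_i\,d\mu$, for $1$-bounded functions $f_i$ on $X$. It suffices to show that
\begin{equation}\label{arc}
\E_{n\in[H]}c(\floor{a(N+n)})-\frac1H\int_0^Hc(\floor{a(N+t)})\,dt
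\end{equation}
is negligible. Indeed, we can cover $[\sqrt N,N]$ by consecutive intervals of this kind. Taking the supremum over $f_0$ then gives the theorem in $L^1$, and hence in $L^2$ by boundedness.

Let $A\geq1$ be tame, put $\theta(m)=a(N)+m/V$, and call $m\in G$ exceptional if $\norm{\theta(m)}\le k/A$ or $m<kQ/A$. The exceptional set has uniform measure $O(1/A)$. Its $\nu$-measure is also $O(1/A)$, by \eqref{progressions} and Proposition \ref{nil} below, applied to a Lipschitz function of $\theta(m)\bmod1$. Also $a'$ varies by a factor $1+O(N^{-\eta})$ on $[N,N+H]$. Hence, by \eqref{taylor}, the expression \eqref{arc} equals
\begin{equation}\label{arc2}
\E_{m\in G}(\nu(m)-1)\,c(\floor{\theta(m)})+O(1/A).
\end{equation}
The set $\Sigma=\{0\le x<Q/A:\{x/V\}<1/A\}$ has density $\gg A^{-2}$. If $m$ is not exceptional and $x_1,\dots,x_k\in\Sigma$, then $x_0=m-x_1-\dots-x_k$ lies in $[0,Q)$ and
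\[
\floor{\theta(m)}=n_0+\dots+n_k,\qquad n_0=\floor{\theta(x_0)},\quad n_j=\floor{x_j/V}\ \ (j\ge1).
\]
Since the transformations commute and preserve $\mu$,
\[
c(n_0+\dots+n_k)=\int\prod_{i=0}^kf_i\Big(\prod_{j=0}^k(T_iT_j^{-1})^{n_j}z\Big)\,d\mu(z),
\]
and the $i$-th factor does not depend on $x_i$. Average over $x_1,\dots,x_k\in\Sigma$, include the indicator functions of $\Sigma$ in the factor with $i=0$, and apply Proposition \ref{cut} with $\ell=1$ for each $z$. This bounds \eqref{arc2} by $O(1/A)$ plus $A^{2k}$ times a negligible quantity. As $A$ is an arbitrary tame quantity, \eqref{arc} cannot be significant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
For every $\lambda>1$, the bound in Theorem \ref{main} is summable along $N=\floor{\lambda^j}$. So the difference of the two averages tends to $0$ almost everywhere along this sequence. The functions are bounded, so letting $\lambda\to1$ gives the same along all $N$.

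Now let $\phi$ be bounded with $\frac1M\int_1^M\phi\to\alpha$, and let $b\to\infty$ have an eventually monotone derivative with $0<b'(t)\ll b(t)/t$. Integration by parts gives $\frac1{b(M)}\int^M\phi\,b'\to\alpha$. By \eqref{derivs}, this applies to both $b=a$ and $b=a^{-1}$. Hence, for a bounded sequence $c$, the function $c(\floor{a(t)})$ has a Ces\`aro limit if and only if $c$ does, and the limits agree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{szem}]
Let $M_0=\floor{\exp((\log M)^\sigma)}$ and let $A\subset[M]^D$ have density at least $2\cdot3^D\delta(M_0)$. On average, $A$ has density at least $2\delta(M_0)$ in the grids $x+q[M_0]^D$ with $x\in[-M,M]^D$ and $1\le q\le M/M_0$. So a proportion at least $\delta(M_0)\ge M_0^{-D}$ of these grids contain a pattern \eqref{pattern} in $A$. A pattern arises from at most $M_0^{D+1}$ grids. Thus $A$ contains $\gg M^{D+1}M_0^{-2D-2}$ patterns, and most of them have $MM_0^{-2D-3}\le m\le M$.

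Take $N$ with $a(N)\asymp M$ and $a(N)\ge M+1$. By \eqref{derivs}, each such $m$ equals $\floor{a(t)}$ for a proportion at least $M_0^{-O(1)}/M$ of $t\in[1,N]$. Apply Theorem \ref{main} to the translations by $v_i$ on $(\Z/M'\Z)^D$, where $M'$ is a large fixed multiple of $M$. If $\sigma$ is small, the resulting normalized count of patterns with $m=\floor{a(n)}$ is at least $M_0^{-O(1)}$. The terms with $m=0$ contribute only $O(1/N)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primes}]
Apply Theorem \ref{main} at $N$ and $2N$, on a cyclic group of order $\asymp a(N)$, to truncations of $\Lambda/\log N$. Up to $o(1)$, this replaces the sum over $n$ by a sum over all $m\in[a(N),a(2N)]$, with a monotone weight that is $O(1/a(N))$ and has total mass $1+o(1)$. The result follows by partial summation from the asymptotic formula for linear forms in the primes \cite{GT10,GT12m,GTZ}.
\end{proof}

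\subsection{Two lemmas on dual functions}
On $\Omega$ we also use the coordinates
\[
y=-(x_1,\dots,x_k)\in Y=G^k,\qquad m=x_0+\dots+x_k.
\]
Then $F\in\cN_0(\ell)$ means that $F(y,\cdot)\in\cN(\ell)$ for every $y$. We identify $Y$ with the subgroup $\{m=0\}$. Let $E_i$ be the $i$-th coordinate subgroup of $G^{k+1}$, and put $S_i=Y\cap(E_0+E_i)$ for $i\in[k]$.

The next lemma converts control by a box norm into correlation with a structured function, without raising the order $\ell$.

\begin{lemma}\label{extract}
Let $\varphi\colon\Omega\to\mathbb C$ satisfy $\E_m|\varphi(y,m)|\le2$ for all $y$. Suppose that $\varphi$ correlates with some element of $\cN_0(\ell)$, and that $\norm F_\bB$ is significant for every $F\in\cN_0(\ell)$ that correlates with $\varphi$. Then, for some significant $\rho$, the function $\varphi$ correlates with a dual function along $\rho\bB$ whose constituents lie in $\cN_0(\ell)$.
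\end{lemma}

\begin{proof}
Let $\mathcal D\subset\cN_0(\ell)$ be the class of products of boundedly many dual functions along $\bB$ with constituents in $\cN_0(\ell)$. It is closed under products, translations and conjugation. Put $\cN_0(0)=\{1\}$. We show, for $r=\ell,\ell-1,\dots,0$, that $\varphi$ correlates with a product $\Xi F$ where $\Xi\in\mathcal D$ and $F\in\cN_0(r)$. The case $r=\ell$ is given, and the case $r=0$ proves the lemma by Lemma \ref{boxes} iii).

Suppose that the claim holds for some $r\ge1$, and let $\varphi'=\varphi\Xi$. For each $y$, replace $F(y,\cdot)$ by a single dual function of order $r$ that maximizes $\operatorname{Re}\E_m\varphi'(y,m)F(y,m)$. Isolating the constituent $g$ with index $(0,\dots,0,1)$, we can write $F=Jg$, where
\[
Jg(y,m)=\E_{b\in G}\,g(y,m+b)J_b(y,m),\qquad J_b\in\cN_0(r-1).
\]
Moreover $Jg'\in\cN_0(r)$ for every $1$-bounded $g'$. The transpose of $J$ is $J^\top\psi(y,m)=\E_b(\psi J_b)(y,m-b)$, so $|J^\top\varphi'|\le2$. Since $g$ correlates with $J^\top\varphi'$, so does $g'=\frac12\overline{J^\top\varphi'}$. In other words, $\Xi\cdot Jg'\in\cN_0(\ell)$ correlates with $\varphi$.

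By hypothesis $\norm{\Xi\cdot Jg'}_\bB$ is significant, so $Jg'$ correlates with some $\Xi'\in\mathcal D$. Now
\[
2\,\overline{\E\,\Xi'\cdot Jg'}=\E\,\varphi'\cdot J\big(\overline{J^\top\Xi'}\big)
=\E_{b,b'}\E_{y,m}\,\varphi'(y,m)\,J_b(y,m)\,\overline{(\Xi'J_{b'})(y,m+b-b')}.
\]
Fixing suitable $b,b'$ gives the claim for $r-1$.
\end{proof}

\begin{lemma}\label{remove}
Let $\bB$ be a list of boxes in $Y$ and $\bC$ a list of boxes in $\Omega$. Let $\Xi$ be a dual function along $(\bB,\bC)$ with constituents $F_{\omega,\omega'}$, and let $\Xi_h$ be the dual function along $\bC$ with constituents $\Delta_hF_{0,\omega'}$. If $\cI_\nu(\Xi;f)$ is significant, then so is $\E_{h\sim(\rho\bB)^*}\cI_\nu(\Xi_h;\Delta_hf)$ for some significant $\rho\le1$.
\end{lemma}

\begin{proof}
We have $\Xi=\E_{c\sim\bC^*}\Phi_c\Psi_c$, where $\Phi_c=\prod_{\omega'\ne0}F_{0,\omega'}(\cdot+\omega'\cdot c)$ and $\Psi_c$ is a dual function along $\bB$. For each $c$ and $m$, apply Lemma \ref{boxes} ii) on $Y\times\{m\}$ to the function $\Phi_cf_1\cdots f_k$. Average over $c$ and over $m$ with weight $\nu$, and use H\"older's inequality.
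\end{proof}

\section{Bounds of polynomial averages}\label{polysection}

In this section we prove the following.

\begin{proposition}\label{PET}
Let $k\ge1$ and suppose that $\nu$ is $\ell$-neutral. There is a list $\bS$ of bounded length, with entries among $S_1,\dots,S_k$, with the following property. If $\cI_\nu(F;f)$ is significant for some $F\in\cN_0(\ell)$, then $\cI_\nu(\Xi;f)$ is significant for some dual function $\Xi$ along $\bS$ with constituents in $\cN_0(\ell)$.
\end{proposition}

\subsection{Graded subgroups and weights}
Let $e_1,\dots,e_k$ be the standard basis of $\Z^k$. A function independent of $x_i$ has the form $f_i(y+me_i)$, and $S_i=Ge_i\subset Y$. So, with $n,u$ as in \eqref{nu},
\[
\cI_\nu(F;f)=\E_u\E_{n\in[H]}\E_{y\in Y}\,F(y,P(n)+u)\prod_{i=1}^kf_i\big(y+(P(n)+u)e_i\big).
\]
Define $\pi\colon(\Z^k)^d\to Y$ by $\pi(v_1,\dots,v_d)=\sum_j\beta_jv_j$. A polynomial map into $(\Z^k)^d$ with integer coefficients is \emph{graded} if its $j$-th component is homogeneous of degree $j$. For instance, $P(n)e_i$ is the image under $\pi$ of the graded polynomial $(ne_i,\dots,n^de_i)$.

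A \emph{graded subgroup} is a fixed product $K=K_1\times\dots\times K_d$ of direct summands of $\Z^k$. Fix a basis of each $K_j$, and let $B(K)$ be the image under $\pi$ of the set of elements of $K$ whose $j$-th component has coordinates in $[-H^j,H^j]$ for all $j$. We call $K$ \emph{full} if some $e_i$ lies in every $K_j$.

A \emph{$K$-weight} is a function on $Y\times\Z$ of the form
\[
W(y,n)=\int_0^1\E_{z\in G^r}\prod_j\phi_j\big(y+\pi\kappa_j(n,h),\,z+R_j(n),\,\zeta\big)\,d\zeta.
\]
Here $r$ and the number of factors are bounded, the $\phi_j$ are $1$-bounded, and the $R_j$ are polynomials of degree at most $d$ with coefficients in $G^r$. The $\kappa_j$ are fixed graded polynomials with values in $K$, in the variable $n$ and in parameters $h$ of size $O(H)$. The $\phi_j$ and $R_j$ may depend on $h$.

Products and conjugates of $K$-weights are $K$-weights. So are the functions obtained by shifting $n$ by parameters, or by shifting $y$ by a constant or by some $\pi\kappa(n,h)$. If $F\in\cN_0(\ell)$, then $F(y,P(n)+u)$ is a weight with all $\kappa_j=0$. Indeed, in a constituent $g_\omega(y,m+\omega\cdot z)$ we can add $m$ to a coordinate $z_i$ with $\omega_i=1$, and $\zeta$ accounts for the convex combination.

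Let $\tau_\rho$ be the distribution of the difference of two independent uniform integers in $[-\rho H,\rho H]$.

\begin{lemma}\label{eliminate}
Let $W$ be a $K$-weight. There are a fixed $s$ and fixed graded $K$-valued polynomials $\kappa_\omega(n,h,h')$, which vanish when $h'=0$ or $\omega=0$, such that for all $1$-bounded $g$ and all $\rho\in(0,1)$,
\[
\big|\E_{y}\E_{n\in[H]}Wg\big|^{2^s}\le\E_{h'\sim\tau_\rho^s}\E_y\E_{n\in[H]}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}g\big(y+\pi\kappa_\omega(n,h,h'),\,n+\omega\cdot h'\big)+O(\rho).
\]
If all $\kappa_j$ are zero, then so are all $\kappa_\omega$.
\end{lemma}

\begin{proof}
We apply PET induction to the factors $\phi_j$ and carry $g$ along. Regard the coefficients of the $R_j$ as indeterminates. The \emph{type} of a family of polynomials in $n$ records the number of distinct leading coefficients in each positive degree. Types are well-ordered by comparing from the top degree down.

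Choose $(\kappa_j,R_j)$ of least degree in $n$, and translate $(y,z)$ by $-(\pi\kappa_j,R_j)$. The van der Corput inequality in $n$, with a shift $h'\sim\tau_\rho$ and error $O(\rho)$, removes the factors that are now independent of $n$. It replaces every other factor by two copies, evaluated at $n$ and $n+h'$. Shifts do not change leading coefficients, so each step after the first lowers the type. After a fixed number of steps, only copies of $g$ remain. They have been translated by integer combinations of shifts of the $\pi\kappa_j$, and these translations agree when $h'=0$. A last translation of $y$ makes $\kappa_0=0$.
\end{proof}

\subsection{Enlarging a graded subgroup}

\begin{lemma}\label{relative}
Suppose that $\nu$ is $\ell$-neutral and that $K$ is not full. There is a list $\bL$ of bounded length at least $2$, each entry of which is either some $S_i$ or $B(K')$ for a non-full graded subgroup $K'\supsetneq K$, with the following property. Let $F\in\cN_0(\ell)$, let $\rho\le1$ be significant, and put $\widetilde F=\E_{b\sim(\rho B(K))^*}F(\cdot+b)$. If $\cI_\nu(\widetilde F;f)$ is significant, then so is $\norm F_\bL$.
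\end{lemma}

\begin{proof}
Let $\delta=|\cI_\nu(\widetilde F;f)|/2$ and $\Phi(y,n)=\widetilde F(y,P(n)+u)$. The average over $u$ is kept on the outside and suppressed. Put $\rho_1=\delta^C\rho$ and $\rho_2=\delta^C\rho_1$, for a large fixed $C$. In Steps 1--3, all lower bounds have the form $\delta^{O(1)}$ with exponents independent of $C$, so errors $O(\delta^C)$ are harmless.

\smallskip
\noindent\textbf{Step 1: Reduction to linear positions.}
Choose a graded complement of $K$ and split each $(ne_i,\dots,n^de_i)$ accordingly. The average takes the form
\begin{equation}\label{config}
\E_h\E_{y,n}\,\Phi(y+\pi q_0(n,h),n)\prod_{j\ge1}W_j(y+\pi q_j(n,h),n),
\end{equation}
at first with no parameters $h$. The $W_j$ are $K$-weights, and the \emph{positions} $q_j$ are fixed graded polynomials with values in the complement. Since $K$ is not full, $q_0-q_j$ is non-constant in $n$ for each $j\ge1$. We always merge weights whose positions differ by a term independent of $n$. By translating $y$, we may assume that $q_0$ has the largest degree in $n$.

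Suppose that the largest degree of a difference of two positions is at least $2$. Then there is $j\ge1$ such that $q_j$ has least degree and $q_0-q_j$ has this largest degree. If the degrees of the positions are not all equal, any $q_j$ of least degree will do; otherwise take $j$ maximizing $\deg(q_0-q_j)$. Translate $y$ by $-\pi q_j$ and remove $W_j$ by Lemma \ref{eliminate}, with parameter $\rho_1$. The new positions are
\[
(q_i-q_j)(n+\omega\cdot h',h),\qquad i\ne j.
\]
We keep the copy of $\Phi$ with $i=0$, $\omega=0$ as the distinguished function, and regard all the other factors as $K$-weights. The distinguished position differs from each of the others by a polynomial that is non-constant in $n$. For $i\ne0$ this is seen by setting $h'=0$, and for $i=0$ it holds because $\deg(q_0-q_j)\ge2$. So we again have an average of the form \eqref{config}, in which the distinguished position has the largest degree.

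Each step after the first lowers the type of the family of positions. We therefore arrive at
\[
\E_h\Big|\E_{y,n}\,\Phi(y,n)\prod_{j\geq1}W_j(y+n\pi\gamma_j(h),n)\Big|\ge\delta^{O(1)},
\]
where each $n\gamma_j(h)$ is a fixed non-zero graded polynomial with values in the complement of $K$.

\smallskip
\noindent\textbf{Step 2: The linear case.}
Now remove $W_1,W_2,\dots$ in turn by Lemma \ref{eliminate}. Removing $W_j$ differences the other factors in the direction $(-\pi\gamma_j(h),1)$, with additional translations by elements $\pi\kappa_\omega\in O(\rho_1)B(K)$. The other weights remain $K$-weights at the same positions. The additional translations change $\Phi$ by only $O(\rho_1/\rho)$, by the definition of $\widetilde F$.

Regard $\Phi$ as a function on $Y\times\Z/H\Z$; this affects all our averages by $O(\rho_1)$. We conclude that, on average over $h$, the function $\Phi$ has box norm at least $\delta^{O(1)}$ along a bounded list of boxes of the form
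\[
A=\{(-v\pi\gamma_j(h),v):|v|\le\rho_1H\}.
\]

\smallskip
\noindent\textbf{Step 3: Removing the shifts of $n$.}
Consider one such box $A$, and let $\Phi'$ be a derivative of $\Phi$ along all the other boxes, with $\norm{\Phi'}_A\ge\delta^{O(1)}$. Then $|\E\,\overline{\Phi'}g|\ge\delta^{O(1)}$ for $g=\E_{b\sim A^*}\Phi'(\cdot+b)$. Outside a proportion $O(\rho_1)$ of the values of $n$, the function $\Phi'$ is a weight with all $\kappa_j=0$. By Lemma \ref{eliminate}, $g$ has box norm at least $\delta^{O(1)}$ along boundedly many copies of $\{(0,v):|v|\le\rho_2H\}$. Since $g$ is almost invariant under $(\rho_2/\rho_1)A$, we may replace $(0,v)$ by $(v\pi\gamma_j(h),0)$. By the triangle inequality we may then replace $g$ by $\Phi'$.

Doing this for each box in turn, we get
\[
\E_h\E_m\,\nu(m)\norm{\widetilde F(\cdot,m)}_{\rho_2\bB_h}^{2^s}\ge\delta^{O(1)},
\]
where $\bB_h$ is a list of $s\ge2$ boxes $\{v\pi\gamma_j(h):|v|\le H\}$ in $Y$. The factor multiplying $\nu(m)$ belongs to $\cN(\ell)$, so by neutrality we may replace $\nu$ by $1$. By Lemma \ref{boxes} i) and positivity, $\E_h\norm{\widetilde F}_{\bB_h}$ is significant, where now the coordinates of $h$ are uniform in $[-H,H]$.

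\smallskip
\noindent\textbf{Step 4: Concatenation.}
Apply Theorem \ref{concat} with a large fixed $q$. Each box becomes one of the form
\[
B=\Big\{\sum_{i=1}^qv_i\pi\gamma(h^{(i)}):|v_i|\le H\Big\},
\]
where $\gamma$ is one of the $\gamma_j$ and the $h^{(i)}$ are independent. Write $\gamma(h)=\sum_\alpha h^\alpha\gamma_\alpha$ with $\gamma_\alpha\ne0$. Then $\gamma_\alpha\notin K$, and $\gamma_\alpha$ lies in the component of $(\Z^k)^d$ of degree $|\alpha|+1$. The measure $B^*$ is the image under $z\mapsto\sum_\alpha z_\alpha\pi\gamma_\alpha$ of the distribution of
\[
z_\alpha=\sum_{i=1}^q(v_i-v_i')(h^{(i)})^\alpha=O(H^{|\alpha|+1}).
\]
For given $h^{(i)}$, this distribution has a non-negative Fourier transform. Hence its largest point mass, averaged over the $h^{(i)}$, is
\[
\int\Sigma(\theta)^q\,d\theta,\qquad\Sigma(\theta)=\E_{h,v,v'}\,e\Big((v-v')\sum_\alpha\theta_\alpha h^\alpha\Big).
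\]
By Weyl's inequality in several variables (the abelian case of \cite[Theorem 8.6]{GT12}), if $\Sigma(\theta)\ge\lambda$ then $\norm{q'\theta_\alpha}\ll\lambda^{-O(1)}H^{-|\alpha|-1}$ for all $\alpha$ and some $1\le q'\ll\lambda^{-O(1)}$. So, for $q$ large, the integral is $\ll\prod_\alpha H^{-|\alpha|-1}$. By Markov's inequality and Lemma \ref{boxes} i), we may replace each $B$ by the box $\{\sum_\alpha z_\alpha\pi\gamma_\alpha:z_\alpha=O(H^{|\alpha|+1})\}$, and the norm of $\widetilde F$ remains significant.

By Lemma \ref{boxes} ii), we may keep just one generator $\gamma_\alpha$ of each box, after a significant dilation. Since $\widetilde F$ is almost invariant, we may add to it a small significant dilate of $B(K)$. By Lemma \ref{boxes} i), we may then enlarge it to $B(K')$, where $K'$ is the smallest graded subgroup containing $K$ and $\gamma_\alpha$. If $K'$ is full, say with $e_i\in K_j'$ for all $j$, we shrink $B(K')$ to a significant dilate of $\{\sum_j\beta_jz_je_i:|z_j|\le H^j\}$, and enlarge this to $S_i$ by Lemma \ref{fill}. Finally, $\norm{\widetilde F}_\bL\le\norm F_\bL$ for the resulting list $\bL$.
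\end{proof}

\begin{proof}[Proof of Proposition \ref{PET}]
Let $\varphi=\nu(m)f_1\cdots f_k$. Say that a list $\bB$ is \emph{reached} if $\varphi$ correlates with a dual function along $\rho\bB$ with constituents in $\cN_0(\ell)$, for some significant $\rho\leq1$. By Lemma \ref{relative} with $K=0$ and Lemma \ref{extract}, some list is reached whose entries are groups $S_i$ or boxes $B(K)$ with $K$ not full. We claim that if $(\bB,B(K))$ is reached, then so is $(\bB,\bL)$, where $\bL$ is the list attached to $K$ by Lemma \ref{relative}. Strictly increasing chains of graded subgroups have length at most $kd+1$, so boundedly many such replacements leave only groups $S_i$.

To prove the claim, write the given dual function as
\[
\Xi[F]=\E_{b\sim(\rho B(K))^*}F(\cdot+b)\Psi_b,
\]
where $F$ is the constituent with index $(0,\dots,0,1)$ and $\Psi_b$ is a dual function along $\rho\bB$. We now let $F$ vary. We have $\cI_\nu(\Xi[F];f)=\E\varphi'F$, where $\varphi'=\E_b(\varphi\Psi_b)(\cdot-b)$ satisfies $|\varphi'|\le\nu(m)$.

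Let $F\in\cN_0(\ell)$ be any function that correlates with $\varphi'$. By Lemma \ref{remove}, the average of $\cI_\nu(\widetilde{\Delta_hF};\Delta_hf)$ over $h\sim(\rho'\bB)^*$ is significant, for some significant $\rho'$. By Lemma \ref{relative}, $\norm{\Delta_hF}_\bL$ is significant for a significant proportion of $h$. Thus $\norm F_{\bB,\bL}$ is significant.

By Lemma \ref{extract}, $\varphi'$ correlates with a dual function $\Xi'$ along a dilate of $(\bB,\bL)$, with constituents in $\cN_0(\ell)$. So $\varphi$ correlates with $\Xi'(\cdot+b)\Psi_b$ for some $b$, and Lemma \ref{boxes} iii) proves the claim.
\end{proof}

\section{The case of a single transformation}\label{singlesection}

Here we show that $\nu$ is $\ell$-neutral. This amounts to counting arithmetic progressions with difference distributed according to $\nu$. We begin with nilsequences.

\begin{proposition}\label{nil}
Fix $\ell$, and let $\eta$ be small in terms of $a$ and $\ell$. Then $\E(\nu-1)1_J\psi$ is negligible for every progression $J\subset[0,Q)$ with tame difference and every tame nilsequence $\psi$ of degree at most $\ell$.
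\end{proposition}

\begin{proof}
We induct on the step $s$ of the underlying group. The case $s=0$ is \eqref{progressions}. Suppose that $s\ge1$ and that the average is significant. By \eqref{progressions}, we can approximate $1_J$ in $L^1(\nu+1)$, to any significant accuracy, by a tame linear combination of phases $e(\theta m)$. We absorb one phase into $\psi$ and expand in vertical frequencies. Thus we may assume that $J=[0,Q)$ and $\psi(m)=F(g(m)\Gamma)$, where $F$ has a tame vertical frequency $\xi$ with respect to $\sG_{(s)}$.

One of $\E\psi$ and $\E\nu\psi$ is significant. In the first case apply Theorem \ref{leng} i) to $g$. In the second case apply it to $g(P(n)+\sum u_iL^i)$ on $[H]^{2d+2}$, and then apply Lemma \ref{smooth} to the polynomials $\chi_i\circ g$, which have degree at most $\ell$. In either case, after multiplying the $\chi_i$ by a bounded integer, the $\chi_i\circ g$ are smooth on $[Q]$ and $\xi$ vanishes on $\sG'_{(s)}$, where $\sG'=\bigcap_i\ker\chi_i$.

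Factor $g=\epsilon g'\gamma$ by Theorem \ref{leng} ii). Split $[0,Q)$ into a tame number of progressions on which $\gamma\Gamma$ is constant and $\epsilon$ is constant to a prescribed significant accuracy. On each of them $\psi(m)$ is close to $F(\epsilon_0\gamma_0\cdot\gamma_0^{-1}g'(m)\gamma_0\Gamma)$, for some $\epsilon_0,\gamma_0$ of tame size. The group $\sG'$ is normal and $F$ is invariant under the central subgroup $\sG'_{(s)}$. So this is a tame nilsequence of degree at most $\ell$ on the group $\sG'/\sG'_{(s)}$, of step at most $s-1$. One of the progressions makes a significant contribution, contrary to the induction hypothesis.
\end{proof}

\begin{proposition}\label{neutral}
If $\eta$ is small in terms of $a$ and $\ell$, then $\nu$ is $\ell$-neutral.
\end{proposition}

\begin{proof}
We may assume $\ell\ge2$. In a dual function of order $\ell$, add the same $x\in G$ to every $h_i$. This expresses it as an average of functions $\E_x\prod_{j=1}^\ell g_j(m+jx)$. Since $Q$ is prime, we can rescale $x$ and the arguments of the $g_j$. It is therefore enough to show that $\cJ_{\nu-1}$ is negligible, where
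\[
\cJ_w(g_1,\dots,g_\ell)=\E_{x,m\in G}\,w(m)\prod_{j=1}^\ell g_j(x+\lambda_jm),\qquad\lambda_j=\ell!/j,
\]
and the $g_j$ are $1$-bounded. By the generalized von Neumann inequality, $|\cJ_1|\le\min_j\norm{g_j}_{U^{\ell-1}}$.

Call a function on $G$ \emph{structured} if $[0,Q)$ splits into boundedly many intervals, on each of which it is a tame nilsequence of degree at most $\ell$. This class is closed under products, conjugation and substitutions $m\mapsto x+\lambda m$ with $\lambda$ a bounded integer. By Theorem \ref{inverse}, applied after splitting $G$ into boundedly many short intervals, every $1$-bounded function with significant $U^\ell$ norm correlates with a structured one.

We assume that $g_j$ is structured for $j$ outside a set $I$, and induct on $|I|$. If $I\subset\{i\}$, replace $x$ by $x-\lambda_im$ and apply Proposition \ref{nil} for each $x$. Now let $|I|\ge2$, put
\[
D_i(x)=\E_m\,\nu(m)\prod_{j\ne i}g_j(x+(\lambda_j-\lambda_i)m),
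\]
and consider two assertions.
\begin{itemize}
\item[$(\mathrm a_s)$] Whenever $\cJ_\nu$ is significant, so is $\norm{D_i}_{U^s}$ for every $i\in I$.
\item[$(\mathrm b_s)$] Whenever $\cJ_\nu$ is significant, so is $\norm{g_i}_{U^s}$ for every $i\in I$.
\end{itemize}
Replacing $g_i$ by $\overline{D_i}$ shows that $(\mathrm b_s)$ implies $(\mathrm a_s)$. Also $(\mathrm a_s)$ holds for some fixed $s\geq\ell$. To see this, pull back the functions by the map $G^{\ell-1}\to G$, $y\mapsto\sum_{j\ne i}(\lambda_j-\lambda_i)y_j$, which sends each coordinate subgroup onto $G$. Then apply Proposition \ref{PET} for the class $\cN_0(1)$, where its hypothesis is trivial, and Lemma \ref{boxes} ii).

Next, $(\mathrm a_s)$ implies $(\mathrm b_{s-1})$ when $s\ge\ell$. Let $i,i'\in I$ be distinct. For a significant proportion of $h\in G^{s-\ell}$, the function $\Delta_hD_{i'}$ has significant $U^\ell$ norm, and so correlates with a structured $\chi_h$. Adjust the phases of the $\chi_h$, put $\chi_h=0$ for the other $h$, and apply Lemma \ref{interchange}. For a significant proportion of $(h^0,h^1)$, we find that $\cJ_\nu$ is significant with a structured function in place of $g_{i'}$ and with $\Delta_{h^0-h^1}g_j$ in place of $g_j$ for $j\ne i'$. By the induction hypothesis, the same holds for $\cJ_1$. Hence $\norm{\Delta_{h^0-h^1}g_i}_{U^{\ell-1}}$ is significant for these $(h^0,h^1)$, which gives $(\mathrm b_{s-1})$.

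It follows that $(\mathrm b_{\ell-1})$ holds. Suppose that $\cJ_{\nu-1}$ is significant. Take $i\in I$, and define $D$ as $D_i$ was defined, with $(\nu-1)/2$ in place of $\nu$. Then $\cJ_{\nu-1}$ remains significant when $g_i$ is replaced by $\overline D$, and so does one of $\cJ_\nu,\cJ_1$. In both cases $\norm D_{U^\ell}$ is significant. Thus $D$ correlates with a structured function, which contradicts the induction hypothesis.
\end{proof}

\section{The general case of Proposition \ref{cut}}\label{generalsection}

We induct on $k$, for all $\ell$ simultaneously. The case $k=0$ is Proposition \ref{neutral}. Let $k\ge1$, and take $\eta$ so small that $\nu$ is $\ell$-neutral and Proposition \ref{cut} holds for $(k-1,\ell+1)$. Put $\bE=(E_1,\dots,E_k)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{dense}
|\cI_1(F;f)|\le\norm F_\bE.
\end{equation}
We say that a list $\bB$ \emph{controls} if $\norm F_\bB$ is significant whenever $F\in\cN_0(\ell)$ and $\cI_\nu(F;f)$ is significant. Our aim is to show that $\bE$ controls.

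\subsection{Step 1: Two uses of the induction hypothesis}
Call $\chi\in\cN_0(\ell)$ \emph{reducible} if, for some $j\in[k]$,
\[
\chi=\psi\prod_{i\in[k]\setminus\{j\}}b_i,
\]
where $\psi\in\cN_j(\ell+1)$ and each $b_i$ is $1$-bounded and independent of $x_i$.
\begin{itemize}
\item[(R1)] If $\chi$ is reducible, then $\cI_{\nu-1}(\chi;f)$ is negligible.
\item[(R2)] If $F\in\cN_0(\ell)$ and $f_1=1$, then $\cI_{\nu-1}(F;f)$ is negligible.
\end{itemize}
For (R1), fix $x_0$ and absorb it by translating $x_j$. What remains is an instance of Proposition \ref{cut} in the variables $x_1,\dots,x_k$, with $x_j$ as the distinguished variable and with the functions $\psi f_j$ and $b_if_i$. For (R2), fix $x_1$ and absorb it by translating $x_0$.

\subsection{Step 2: Passing to $f_1$ and back}

\begin{lemma}\label{back}
Let $\bS$ be a list, possibly empty, with entries among $S_1,\dots,S_k$. Suppose that whenever $\cI_\nu(F;f)$ is significant for some $F\in\cN_0(\ell)$, there are reducible $\chi_h$ such that $\E_{h\sim\bS^*}|\cI_\nu(\chi_h;\Delta_hf)|$ is significant. Then $(\bS,\bE)$ controls.
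\end{lemma}

\begin{proof}
Let $\cI_\nu(F;f)$ be significant. Put $\Phi=Ff_2\cdots f_k$ and
\[
D(x)=\E_m\,\nu(m)\Phi(x^{(m)}),
\]
where $x^{(m)}$ is obtained from $x$ by changing $x_1$ so that the coordinates sum to $m$. The function $D$ is $1$-bounded and independent of $x_1$, and $\cI_\nu(F;f)=\E f_1D$. So we may replace $f_1$ by $\overline D$. By the hypothesis and (R1),
\[
\E_h\Big|\E_x\,\overline{\Delta_hD}\cdot\chi_h\prod_{i\ge2}\Delta_hf_i\Big|
\]
is significant. For each $h$, fix the best value of $x_1$ in the factors other than $\Delta_hD$, and adjust the phase. We find that $\E_h\E_x\,\Delta_hD\cdot\chi_h'\prod_{i\ge2}b_{i,h}$ is significant, where $\chi_h'\in\cN_0(\ell)$ is independent of $x_1$, and $b_{i,h}$ is $1$-bounded and independent of $x_1$ and $x_i$.

Now apply Lemma \ref{interchange}, noting that $(x+v)^{(m)}=x^{(m)}+v$ for $v\in Y$. For a significant proportion of $(h^0,h^1)$, the quantity
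\[
\cI_\nu\big(\chi''\cdot\Delta_{h^0-h^1}F;\ 1,f_2'',\dots,f_k''\big)
\]
is significant. Here $\chi''\in\cN_0(\ell)$ is independent of $x_1$, each $f_i''$ is $1$-bounded and independent of $x_i$, and these functions depend on $(h^0,h^1)$. By (R2) we may replace $\nu$ by $1$. Then \eqref{dense}, with $\chi''$ in the role of $f_1$, shows that $\norm{\Delta_{h^0-h^1}F}_\bE$ is significant. Hence so is $\norm F_{\bS,\bE}$.
\end{proof}

\subsection{Step 3: A first controlling list}
Write the list given by Proposition \ref{PET} as $(\bS,S_j)$. If $\cI_\nu(F;f)$ is significant, then by that proposition and Lemma \ref{remove}, so is $\E_{h\sim\bS^*}\cI_\nu(\Xi_h;\Delta_hf)$. Here $\Xi_h\in\cN_0(\ell)$ is a dual function along the single group $S_j$, so it is $S_j$-invariant. For such a function, a shift of $x_j$ has the same effect as the same shift of $x_0$. Thus $\Xi_h\in\cN_j(\ell)$, and $\Xi_h$ is reducible. By Lemma \ref{back}, the list $(\bS,\bE)$ controls.

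\subsection{Step 4: Removing one direction}
We claim that if $(\bS,S_j,\bE)$ controls, then so does $(\bS,\bE)$.

Suppose that $\Phi\in\cN_0(\ell)$ and that $\norm\Phi_{S_j}$ is significant. Then $\overline\Phi$ correlates with the $S_j$-invariant function $g=\E_{v\in S_j}\Phi(\cdot+v)$. Apply Lemma \ref{boxes} ii) on each coset of $E_0$. It shows that $g$ has significant norm along $\ell$ copies of $E_0$. By invariance this equals its norm along $\ell$ copies of $E_j$, which is at most that of $\Phi$. Applying this to the derivatives of $F$ along $(\bS,\bE)$, we see that $(\bS,\bC)$ controls, where $\bC$ consists of $\ell+1$ copies of $E_j$ and one copy of each $E_i$ with $i\in[k]\setminus\{j\}$.

Let $\cI_\nu(F;f)$ be significant. By Lemmas \ref{extract} and \ref{remove}, $\E_{h\sim\bS^*}\cI_\nu(\Xi_h;\Delta_hf)$ is significant, where $\Xi_h$ is a dual function along $\bC$ with constituents in $\cN_0(\ell)$. For $i\in[k]\setminus\{j\}$, write the increment along $E_i$ as $x_i'-x_i$, and fix the $x_i'$. Each factor of $\Xi_h$ that involves no increment along $E_j$ is then independent of some such $x_i$. The remaining factors, averaged over the increments along $E_j$, form an element of $\cN_j(\ell+1)$. Fixing variables other than $x_0$ preserves $\cN_0(\ell)$. Thus $\Xi_h$ is an average of reducible functions, and the claim follows from Lemma \ref{back}.

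\subsection{Finishing the proof}
By Steps 3 and 4, the list $\bE$ controls. Together with \eqref{dense}, this shows that $\norm F_\bE$ is significant whenever $F\in\cN_0(\ell)$ and $\cI_{\nu-1}(F;f)$ is significant.

Suppose that this happens for some $F$ and $f$. By Lemma \ref{extract}, the function $(\nu(m)-1)f_1\cdots f_k$ correlates with a dual function along $\bE$. As in Step 4, such a function is an average of products $b_1\cdots b_k$ in $\cN_0(\ell)$, with $b_i$ independent of $x_i$. These products are reducible, which contradicts (R1). This proves Proposition \ref{cut}.\qed

\appendix
\section{Some properties of Hardy sequences}

We keep the notation of Section \ref{reduction}.

\subsection{The Taylor coefficients}

\begin{lemma}\label{fill}
Let $\eta$ be small in terms of $a$, and let $z_j$ be independent uniform integers in $[-H^j,H^j]$. Then $\sum_{j=1}^d\beta_jz_j$ takes each value modulo $Q$ with probability $O(1/Q)$.
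\end{lemma}

\begin{proof}
We have $a^{(j)}\succ t^{\e-j}$ for every $j\ge1$, since otherwise $j$ integrations would contradict \eqref{sep}. We claim that $a^{(j)}(N)\ll|a^{(j+1)}(N)|H^{j+1}$. If $|a^{(j)}|$ tends to $0$ or $\infty$, this follows from \eqref{derivs}. Otherwise $a^{(j)}$ is bounded and $j\le C_0$, and the right side is at least $N^{\e-(j+1)\eta}\ge1$.

Let $M_j=\max_{i\ge j}|\beta_i|H^i$, so that $M_d=H^d$ and $M_1\asymp Q$. The claim gives $\beta_j\ll M_{j+1}$ for $j\le d-2$, and the same holds for $j=d-1$ by the choice of $d$. The sum $\sum_{i\ge j}\beta_iz_i$ is $O(M_j)$. We show by downward induction that its point masses are $O(1/M_j)$. This is clear for $j=d$, and the step is immediate if $M_j=M_{j+1}$. If $M_j=|\beta_j|H^j$, then only $O(M_{j+1}/|\beta_j|)$ values of $z_j$ can lead to a given sum, and each contributes $O(H^{-j}M_{j+1}^{-1})$.
\end{proof}

\subsection{Polynomials in a separated function}

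\begin{lemma}\label{remez}
Let $\phi_1\prec\dots\prec\phi_r$ be fixed elements of $\mathcal H$ of polynomial size, and let $\phi=\sum c_i\phi_i$, where the real coefficients may depend on $N$. Every interval in $[N,2N]$ of length $\theta N$ has a subinterval of length $\gg\theta N$ on which
\[
|\phi|\ge\theta^{r-1}N^{-o(1)}\max_i|c_i\phi_i(N)|.
\]
\end{lemma}

\begin{proof}
This is clear if $r=1$, or if $|c_1\phi_1(N)|$ exceeds a large multiple of $A=\max_{i\ge2}|c_i\phi_i(N)|$. In the remaining case it suffices to prove the bound with $A$ in place of the maximum. For $i\ge2$, the functions $(\phi_i/\phi_1)'$ have distinct growth rates by L'H\^opital's rule, and have size $|\phi_i/\phi_1|t^{-1+o(1)}$ by \eqref{derivs}. By induction,
\[
|(\phi/\phi_1)'|\ge\theta^{r-2}N^{-1-o(1)}A/|\phi_1(N)|
\]
on a subinterval of length $\gg\theta N$. Integrating gives the required bound on its first or its last third.
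\end{proof}

The next lemma is the reason why $\eta$ must be small in terms of the degree.

\begin{lemma}\label{resonance}
Fix $\ell$, and let $\eta$ be small in terms of $a$ and $\ell$. Let $R\in\R[x]$ have degree at most $\ell$, with $|R'|\le N^{2\eta}$ on $[a(N),a(N+H)]$. Let $Z\in\Z[t]$ have bounded degree, and suppose that $|R(a(t))-Z(t)|\le N^\eta$ on $[N,N+H]$. Then $Z$ is constant for large $N$.
\end{lemma}

\begin{proof}
In this proof, the constants in exponents $O(\eta)$ depend only on $a$ and $\ell$. Suppose that $Z$ has degree $j\ge1$. Its oscillation on the interval is $\gg H^j$ and at most $N^{C_0+1}$, so $j\le2C_0+2$. The interval $[a(N),a(N+H)]$ has length $\gg a(N)N^{-\eta}$. Hence $R(x)=\sum r_ix^i$ satisfies
\[
r_i\ll N^{O(\eta)}a(N)^{1-i}\le N^{-\e+O(\eta)}\qquad(i\ge2).
\]
Let $\mathcal V$ be the span of $a,\dots,a^\ell$ and the polynomials of degree at most $2C_0+2$. Choose a basis $\phi_1\prec\dots\prec\phi_r$ of $\mathcal V$ and write $R(a)-Z=\sum c_i\phi_i$. The $c_i$ are at most $N^{O(1)}$, so the $\phi_i$ that decay faster than every power contribute $o(1)$. For the others, Lemma \ref{remez} gives $|c_i\phi_i(N)|\le N^{O(\eta)}$.

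By \eqref{sep}, if $p+ca\prec t^{\e/2}$ with $p\in\R[t]$, then $c=0$ and $p$ is constant. So there is a fixed linear functional $\lambda$ on $\mathcal V$ that extracts the coefficient of $t^j$ from a polynomial, and vanishes on $a$ and on every $\phi\prec t^{\e/2}$. Then
\[
\lambda(R(a)-Z)\ll N^{-\e/2+O(\eta)},\qquad\lambda(R(a))\ll N^{-\e+O(\eta)}.
\]
For small $\eta$ this contradicts $|\lambda(Z)|\ge1$.
\end{proof}

\begin{lemma}\label{smooth}
Fix $\ell$, and let $\eta$ be small in terms of $a$ and $\ell$. Let $R\in\R[m]$ have degree at most $\ell$. If the polynomial $R(P(n)+\sum_iu_iL^i)$ in $(n,u_0,\dots,u_{2d})$ is smooth on $[H]^{2d+2}$, then $\ell!R$ is smooth on $[Q]$.
\end{lemma}

\begin{proof}
We write $A$ for tame quantities that may change from line to line. Let $R=\sum r_jm^j$. The coefficients of the monomials of degree $j$ in the $u_i$ alone show that $\norm{\ell!r_jL^i}\le AH^{-j}$ for $j\ge1$ and $0\le i\le2dj$. Since $AL/H=o(1)$, induction on $i$ gives $\norm{\ell!r_j}\le AU^{-j}$. Multiply $R$ by $\ell!$ and subtract a polynomial with integer coefficients. The hypothesis is preserved, and now $|r_j|\le AU^{-j}$.

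Let $R_0=R$ and $R_{j+1}(m)=R_j(m+U)-R_j(m)$. Each $R_j(0)$ is tame. We show by downward induction on $j$ that $R_j$ is bounded on $[0,Q]$ by a tame quantity. For $j=0$ this is the lemma, and for $j>\ell$ it is trivial.

Suppose that it holds for $j+1$. Newton's formula expresses $UR_j'$ as a fixed linear combination of $R_{j+1},\dots,R_\ell$, so $|R_j'|\le A/U$ on $[-Q,2Q]$. By hypothesis, $R(P(n)+\sum u_iL^i)$ is the sum of a polynomial with integer coefficients and a polynomial that is tame when all the variables are $O(H)$. Take $j$ differences of step $H$ in $u_{2d}$ and then set all $u_i=0$. This gives $Z\in\Z[t]$, of degree at most $\ell d$, with
\[
R_j(P(t))=Z(t)+O(A)\qquad\text{for all real }t\in[0,H].
\]
By \eqref{taylor} and the bound on $R_j'$, we may replace $P(t)$ here by $V(a(N+t)-a(N))$. The polynomial $x\mapsto R_j(V(x-a(N)))$ has derivative at most $AV/U\le N^{2\eta}$ on $[a(N),a(N+H)]$. By Lemma \ref{resonance}, $Z$ is constant. So $R_j$ is tame on $P([0,H])\supset[0,Q/2]$, and hence on $[0,Q]$.
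\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, preprint (2025).

\bibitem{Be} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7 (1987), 337--349.

\bibitem{BKQW} M. Boshernitzan, G. Kolesnik, A. Quas and M. Wierdl, \emph{Ergodic averaging sequences}, J. Anal. Math. 95 (2005), 63--103.

\bibitem{Bo} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990), 140--161.

\bibitem{Da1} L. Daskalakis, \emph{Pointwise ergodic theorems for non-conventional bilinear averages along $(\lfloor n^c\rfloor,-\lfloor n^c\rfloor)$}, arXiv:2503.03976.

\bibitem{Da2} L. Daskalakis, \emph{Ergodic theorems for bilinear averages, Roth's theorem and corners along fractional powers}, arXiv:2504.18307.

\bibitem{DKKST} S. Donoso, A. Koutsogiannis, B. Kuca, W. Sun and K. Tsinas, \emph{Seminorm estimates and joint ergodicity for pairwise independent Hardy sequences}, arXiv:2410.15130.

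\bibitem{DS} S. Donoso and W. Sun, \emph{Pointwise convergence of some multiple ergodic averages}, Adv. Math. 330 (2018), 946--996.

\bibitem{Fr09} N. Frantzikinakis, \emph{Equidistribution of sparse sequences on nilmanifolds}, J. Anal. Math. 109 (2009), 353--395.

\bibitem{Fr10} N. Frantzikinakis, \emph{Multiple recurrence and convergence for Hardy sequences of polynomial growth}, J. Anal. Math. 112 (2010), 79--135.

\bibitem{Fr16} N. Frantzikinakis, \emph{Some open problems on multiple ergodic averages}, Bull. Hellenic Math. Soc. 60 (2016), 41--90.

\bibitem{FK1} N. Frantzikinakis and B. Kuca, \emph{Joint ergodicity for commuting transformations and applications to polynomial sequences}, Invent. Math. 239 (2025), 621--706.

\bibitem{FK2} N. Frantzikinakis and B. Kuca, \emph{Ergodic averages for sparse corners}, arXiv:2510.27627.

\bibitem{FW} N. Frantzikinakis and M. Wierdl, \emph{A Hardy field extension of Szemer\'edi's theorem}, Adv. Math. 222 (2009), 1--43.

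\bibitem{GT10} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540; erratum, 179 (2014), 1175--1183.

\bibitem{GT12m} B. Green and T. Tao, \emph{The M\"obius function is strongly orthogonal to nilsequences}, Ann. of Math. 175 (2012), 541--566.

\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012), 1231--1372.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, preprint (2025).

\bibitem{KKL1} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{KKL2} N. Kravitz, B. Kuca and J. Leng, \emph{Corners with polynomial side length}, arXiv:2407.08637.

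\bibitem{Le} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS1} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{LSS2} J. Leng, A. Sah and M. Sawhney, \emph{Improved bounds for Szemer\'edi's theorem}, arXiv:2402.17995.

\bibitem{Mo} H. Mousavi, \emph{Polynomial configurations and pointwise averages along Piatetski-Shapiro sequences}, arXiv:2609.01847.

\bibitem{OAI} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint (2026), github.com/openai/math.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024), 865--903.

\bibitem{Tao06} T. Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's theorem}, Electron. J. Combin. 13 (2006), R99.

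\bibitem{Tao08} T. Tao, \emph{Norm convergence of multiple ergodic averages for commuting transformations}, Ergodic Theory Dynam. Systems 28 (2008), 657--688.

\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. (2016), Paper No. 13.

\bibitem{Ts} K. Tsinas, \emph{Joint ergodicity of Hardy field sequences}, Trans. Amer. Math. Soc. 376 (2023), 3191--3263; arXiv:2109.07941.

\end{thebibliography}

\end{document}
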